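\documentclass{amsart}
\usepackage{amssymb}

\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\cL{{\mathcal L}}
\def\cE{{\mathcal E}}
\def\cP{{\mathcal P}}
\def\Aut{\mathrm{Aut}}
\def\Bir{\mathrm{Bir}}
\def\Alb{\mathrm{Alb}}
\def\Pic{\mathrm{Pic}}
\def\He{\mathrm{Heis}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{sect}[thm]{}

\title[Jordan groups]{Jordan groups and affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an affine variety birational to $A\times\P^r$ has Jordan automorphism group if $A$ is a simple abelian variety of dimension at least $r-1$, and we give a similar criterion for all affine varieties. We also prove that $3g+1$ is the least dimension of an affine variety on which the Heisenberg groups of order $p^{2g+1}$ act faithfully for infinitely many primes $p$.
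\end{abstract}

\maketitle

\section{Introduction}

We work over an algebraically closed field $k$ of characteristic zero, and varieties are {\sl irreducible}. The groups of biregular and birational automorphisms of a variety $X$ are denoted by $\Aut(X)$ and $\Bir(X)$. We write $\Alb(X)$ for the Albanese variety of a smooth projective model of $X$, and $r(X)$ for the dimension of a general fiber of the maximal rationally connected (MRC) fibration of $X$. For an odd prime $p$, the {\sl Heisenberg group} $\He_g(p)$ is the extraspecial group of order $p^{2g+1}$ and exponent $p$.

\begin{defn}[\cite{Popov}]
A group is {\sl Jordan} if its finite subgroups have normal commutative subgroups of uniformly bounded index.
\end{defn}

The word ``normal'' may be omitted here. A group that contains $\He_g(p)$ for infinitely many $p$ is not Jordan.

V.~L.~Popov \cite[Sect. 2]{Popov} asked whether automorphism groups of varieties, and of affine varieties in particular, are Jordan. By results of Prokhorov and Shramov \cite{PS} and Birkar \cite{Birkar}, even $\Bir(X)$ is Jordan if $r(X)=0$ or $\Alb(X)=0$. On the other hand, Zarhin \cite{Zarhin} used theta groups to show that $\Bir(A\times\P^r)$ is not Jordan if $A$ is an abelian variety of dimension $g\ge1$ and $r\ge 1$. These theta groups contain $\He_g(p)$ for all large $p$. The models of $A\times\P^r$ are therefore the basic test for Popov's question.

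Bandman and Zarhin \cite{BZ1} proved that all models have Jordan automorphism groups when $g=r=1$, which settled the case of surfaces. In \cite{BZ2} they treated quasi-projective models for $r=1$ and arbitrary $g$, and quasi-projective threefolds other than those with $g=1$, $r=2$. Meng and Zhang \cite{MZ} proved that $\Aut(X)$ is Jordan for every projective $X$. Our first result applies to affine varieties with arbitrarily large $r$.

\begin{thm}
\label{jordan}
Let $X$ be an affine variety. Then $\Aut(X)$ is Jordan, unless $\Alb(X)$ contains an abelian subvariety of some dimension $g\ge1$ with
$$g+2\le r(X)\le \dim X-g.$$
\end{thm}

Some restriction on $r(X)$ is needed for every abelian variety.

\begin{thm}
\label{example}
Let $A$ be an abelian variety of dimension $g\ge1$. There is a Zariski locally trivial $\A^{2g+1}$-bundle $X\to A$, with $X$ affine, that has the following property. For every sufficiently large prime $p\equiv1 \pmod{g+1}$ the group $\He_g(p)$ acts faithfully on $X$, covering the translations of $A$ by $A[p]$.
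\end{thm}

Our main result says that the dimension of these examples is optimal for every $g$. No assumption is made on singularities or on the birational type.

\begin{thm}
\label{sharp}
Let $g$ and $d$ be positive integers. There is an affine variety $X$ of dimension $d$ such that $\Aut(X)$ contains $\He_g(p)$ for infinitely many primes $p$ if and only if $d\ge 3g+1$.
\end{thm}

For comparison, the same groups act birationally on $A\times\P^1$, which has dimension $g+1$.

\begin{cor}
\label{product}
Let $A\ne0$ be an abelian variety, and let $g$ be the least dimension of its nonzero abelian subvarieties.
\begin{itemize}
\item[(i)] If $r\le g+1$, then every affine variety birational to $A\times\P^r$ has Jordan automorphism group.
\item[(ii)] If $r\ge 2g+1$, then some smooth affine variety birational to $A\times\P^r$ has non-Jordan automorphism group.
\end{itemize}
\end{cor}

\begin{proof}
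Part (i) follows from Theorem \ref{jordan}. For (ii), apply Theorem \ref{example} to an abelian subvariety $A_0\subset A$ of dimension $g$. This gives a bundle $X\to A_0$. Choose a homomorphism $A\to A_0$ whose restriction to $A_0$ is an isogeny. Let $A_U\subset A$ be the preimage of a dense affine open set $U\subset A/A_0$. Then $X\times_{A_0}A_U$ is smooth and birational to $A\times\P^{2g+1}$. It is finite over $X\times U$, hence affine. The isogeny is bijective on $A_0[p]$ for large $p$, so the action of $\He_g(p)$ lifts. Now multiply by $\A^{r-2g-1}$.
\end{proof}

\begin{rem}
For $g\ge2$, Corollary \ref{product} leaves the range $g+2\le r\le 2g$ undecided. Also, our proofs of Theorems \ref{jordan} and \ref{sharp} use affineness in an essential way. They do not cover the non-affine varieties of \cite{BZ1,BZ2}, and we do not know whether these two theorems hold for all varieties.
\end{rem}

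\begin{rem}
The proof of Theorem \ref{example} combines Zarhin's use of theta groups with Jouanolou's affine torsors \cite{Jou} and Danielewski's fiber product trick \cite{Dan}. The idea of completing a theta-equivariant line bundle to an equivariant bundle that becomes trivial when the action is forgotten comes from work on diffeomorphism groups \cite{CPS,Mundet,Szabo}.
\end{rem}

Section \ref{transl} reduces our questions to groups that act on an abelian variety by translations. Section \ref{invar} bounds the dimensions of invariant subvarieties from below. The three theorems are proved in Sections \ref{pfjordan}, \ref{pfexample} and \ref{pfsharp}.

\section{Translations}
\label{transl}

\begin{sect}
A variety and countably many of its automorphisms are defined over a countable algebraically closed field, which embeds in $\C$. Extensions of algebraically closed fields change neither $r(X)$ nor the dimensions of the abelian subvarieties of $\Alb(X)$. So for Theorem \ref{jordan} and the ``only if'' part of Theorem \ref{sharp} we may take $k=\C$. We do so in Sections \ref{transl}--\ref{pfjordan} and \ref{pfsharp}.

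Let $G_1,G_2,\dots$ be finite subgroups of $\Aut(X)$, and let $\Gamma$ be the countable group that they generate. {\sl Thinning} means passing to a subsequence and replacing the $G_n$ by subgroups of uniformly bounded index; the group $\Gamma$ changes accordingly. By Minkowski's theorem, the finite groups of automorphisms of a finitely generated commutative group have bounded order. Hence an action of $\Gamma$ on such a group, or on a finite set, becomes trivial after thinning.
\end{sect}

\begin{defn}
A rational map $\pi:X\dashrightarrow A$ to an abelian variety is {\sl admissible} if there is a homomorphism $\Gamma\to A$, $\gamma\mapsto\bar\gamma$, such that $\pi\circ\gamma=\pi+\bar\gamma$ and the image of $\Gamma$ is Zariski dense in $A$ after every thinning.
\end{defn}

\begin{sect}
\label{generic}
We use the same term for other varieties on which $\Gamma$ acts, faithfully or not. Suppose that $\pi$ is admissible and $X$ is smooth. Then $\pi$ is dominant, and it is a morphism by Weil's theorem. The $\Gamma$-translates of any dense open subset cover $A$, so the generic properties of $\pi$ hold everywhere. In particular, $\pi$ is smooth and surjective, and it is a locally trivial topological fibration \cite[Cor. 5.1]{Verdier}. If its general fiber is irreducible, then so is every fiber.
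\end{sect}

\begin{lem}
\label{reduction}
Let $X$ be affine. After thinning, there are a normal affine variety $X_1$ with a faithful $\Gamma$-action and an admissible map $X_1\dashrightarrow A$ with the following properties. The general fiber is irreducible, rationally connected and of dimension $r(X)$; the variety $A$ is isogenous to an abelian subvariety of $\Alb(X)$; and
$$\dim X_1=\dim A+r(X)\le\dim X.$$
\end{lem}

\begin{proof}
Let $\phi:X\dashrightarrow Y$ be the MRC fibration. It is $\Bir(X)$-equivariant and $Y$ is not uniruled. By \cite[Sect. 4 and 5]{PS}, we may choose $Y$ projective and terminal, and such that all elements of $\Bir(Y)$ are isomorphisms in codimension one. They act on the finitely generated group of Weil divisors modulo algebraic equivalence, and after thinning $\Gamma$ acts on it trivially. Since $Y$ has rational singularities, algebraically trivial Weil divisors are $\Q$-Cartier. Thus $\Gamma$ takes an ample divisor to algebraically equivalent ample divisors, and acts on $Y$ biregularly.

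The automorphisms that preserve an ample numerical class form an algebraic group. So after thinning $\Gamma$ acts through $\Aut^0(Y)$. This is an abelian variety, because $Y$ is not uniruled. It is isogenous to a subvariety of $\Alb(Y)=\Alb(X)$ by the Nishi--Matsumura theorem \cite{Matsumura}.

Let $A_1\subset\Aut^0(Y)$ be an abelian subvariety of least dimension that contains the image of $\Gamma$ after some thinning, and perform this thinning. After any further thinning the image of $\Gamma$ is dense in $A_1$. Indeed, one more thinning puts it in the identity component of its closure.

Choose dense open sets on which $\phi:X^\circ\to Y^\circ$ is a smooth surjective morphism with irreducible rationally connected fibers. A very general point $x\in X$ has trivial stabilizer in $\Gamma$ and satisfies $\Gamma x\subset X^\circ$. Let $A$ be the $A_1$-orbit of $\phi(x)$. The preimage of $A$ in $X^\circ$ is irreducible, and its closure in $X$ is $\Gamma$-invariant. Take for $X_1$ the normalization of this closure.
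\end{proof}

\section{Invariant subvarieties}
\label{invar}

In this section $A$ is an abelian variety of dimension $q$, and $\ell$ is a prime. Recall that an affine variety of dimension $n$ has no cohomology above degree $n$ with coefficients in a local system. If it is smooth, then it has no cohomology with compact support below degree $n$.

\begin{lem}
\label{dimension}
Let $F$ be a smooth affine variety and $f:F\to A$ a smooth morphism such that all sheaves $R^if_!\F_\ell$ are locally constant. If $H^j(F_a;\F_\ell)\ne0$ for some fiber $F_a$, then $\dim F\ge 2q+j$.
\end{lem}

\begin{proof}
Put $e=\dim F-q$, and let $i$ be minimal with $R^if_!\F_\ell\neq0$. Poincar\'e duality on $F_a$ gives $i\le 2e-j$. Pull $F$ back by an isogeny that makes $R^if_!\F_\ell$ constant. The result $F'$ is smooth and affine, and $H^i_c(F';\F_\ell)\ne0$ by the Leray spectral sequence. Hence $e+q\le i\le 2e-j$, that is, $e\ge q+j$.
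\end{proof}

\begin{lem}
\label{smith}
Let $W$ be smooth and affine, and let $\pi:W\to A$ be admissible. Then Lemma \ref{dimension} applies to $W$. If $c$ is an automorphism of $W$ of order $\ell$ with $\pi\circ c=\pi$, then it also applies to every component of the fixed locus $W^c$.
\end{lem}

\begin{proof}
The first assertion follows from Sect. \ref{generic}. The locus $W^c$ is smooth and affine. It is smooth over $A$, since $d\pi$ remains surjective on $c$-invariant tangent vectors.

Let $c$ act freely on a sphere $\Sigma$ of large odd dimension, and consider
$$\rho:(W\times\Sigma)/\langle c\rangle\to A.$$
The cells of $\Sigma/\langle c\rangle$ give a spectral sequence that converges to $R^i\rho_!\F_\ell$ and starts from sums of the locally constant sheaves $R^j\pi_!\F_\ell$. So $R^i\rho_!\F_\ell$ is locally constant. Take $i$ with $2\dim W<i<\dim\Sigma-1$. The free part $W\setminus W^c$ contributes nothing in degrees $i$ and $i+1$. Therefore
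$$R^i\rho_!\F_\ell\cong\bigoplus_j R^j(\pi|_{W^c})_!\F_\ell .$$
A direct summand of a locally constant sheaf is locally constant, which proves the lemma.
\end{proof}

\begin{sect}
\label{resolution}
Functorial resolution \cite[Ch. 3]{Kollar} gives a $\Gamma$-equivariant resolution of singularities $f:\tilde X\to X$ that is a composition of blow ups with invariant centers. In particular, $\tilde X$ carries a $\Gamma$-equivariant $f$-ample line bundle. We may also arrange that the preimage of a given proper invariant subvariety is a divisor with simple normal crossings.
\end{sect}

The next lemma lets us handle singularities. Its point is that $\pi$ need not be defined anywhere on $W$.

\begin{lem}
\label{minimal}
Let $X$ be affine and let $\pi:X\dashrightarrow A$ be admissible. After thinning, any given nonempty closed invariant subset of $X$ contains a closed invariant subvariety $W$ with the following properties.
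\begin{itemize}
\item[(i)] $W$ has no proper nonempty closed invariant subsets, even after further thinning. In particular, $W$ is smooth.
\item[(ii)] There are an integer $\chi\ne0$ and a morphism $W\to A$ that is admissible for the homomorphism $\gamma\mapsto\chi\bar\gamma$. In particular, $\dim W\ge 2q$.
\end{itemize}
\end{lem}

\begin{proof}
Choose $W$ of least dimension among the closed subvarieties of the given set that become invariant after thinning. Then (i) holds, since thinning makes the components of an invariant set invariant.

Let $f:\tilde X\to X$ be as in Sect. \ref{resolution}, so that $\pi$ is a morphism on $\tilde X$. The scheme $\tilde W=f^{-1}(W)$ is flat over $W$, by generic flatness and (i). Choose an equivariant line bundle $\cL$ on $\tilde W$ whose Euler characteristic $\chi$ on the fibers is positive. Let $\cP$ be the Poincar\'e bundle on $A\times\hat A$. Consider the line bundle
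$$\mathcal D=\det R(f\times1)_*\bigl(\cL\otimes(\pi\times1)^*\cP\bigr)$$
on $W\times\hat A$. Translation by $a\in A$ multiplies $\cP$ by the pullback of $\cP_a\in\Pic^0(\hat A)$. Hence
$$\mathcal D_{\gamma w}\cong\mathcal D_w\otimes\cP_{\bar\gamma}^{\otimes\chi}.$$
So $w\mapsto\mathcal D_w$ is the required morphism to a coset of $\Pic^0(\hat A)=A$. The bound on $\dim W$ is the case $j=0$ of Lemma \ref{dimension}.
\end{proof}

\section{Proof of Theorem \ref{jordan}}
\label{pfjordan}

\begin{lem}
\label{line}
Let $X$ be smooth and let $\pi:X\to A$ be admissible, with irreducible fibers. Put $K=\C(A)$. Let $u$ be a nowhere vanishing section, over the generic fiber, of a $\Gamma$-equivariant line bundle on $X$. If the line $Ku$ is $\Gamma$-invariant, then $[\Gamma,\Gamma]$ fixes $u$.
\end{lem}

\begin{proof}
Since $\pi$ is smooth with irreducible fibers, $\mathrm{div}(u)=\pi^*D$ for a divisor $D$ on $A$. Write $\gamma^*u=f_\gamma u$. Then $\mathrm{div}(f_\gamma)=t_{\bar\gamma}^*D-D$, where $t_a$ is translation by $a$. Thus $\Gamma$ acts on $Ku$ through the theta group of $\mathcal O_A(D)$. The class of $D$ is invariant under a dense set of translations, so it lies in $\Pic^0(A)$. The theta group of such a class is commutative \cite[Sect. 23]{Mumford}.
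\end{proof}

\begin{sect}
Suppose that $\Aut(X)$ is not Jordan. Choose finite subgroups $G_n$ in which the least index of a commutative subgroup tends to infinity. This property survives thinning. Replace $X$ by the variety $X_1$ of Lemma \ref{reduction}, and put $q=\dim A$, $r=r(X)$. We have $q\ge1$, because $\Bir$ of a rationally connected variety is Jordan \cite{PS,Birkar}. It remains to prove that $r\ge q+2$. So assume that
$$\dim X=q+r\le 2q+1.$$

Since $X$ is normal, its singular locus has dimension at most $2q-1$. By Lemma \ref{minimal} it is empty. Thus $\pi:X\to A$ is a smooth morphism with irreducible fibers. Let $S$ be a very general fiber. By Lemma \ref{dimension}, $H^j(S;\F_\ell)=0$ for all $j\ge2$ and all $\ell$. Hence $H^j(S;\Z)=0$ for $j\ge2$.

Let $\bar S$ be a smooth projective closure of $S$, with boundary components $D_i$. It is rationally connected, so $H^1(\bar S;\Z)=0$ and $H^2(\bar S;\Z)=\Pic(\bar S)$. We obtain an exact sequence
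$$0\to H^1(S;\Z)\to\bigoplus\Z D_i\to\Pic(\bar S)\to H^2(S;\Z)=0.$$
It shows that $\Pic(S)=0$ and that $H^1(S;\Z)\cong\Z^b$ is the group of units of $S$ modulo constants. The geometric generic fiber has the same Picard group and the same group of units modulo constants.

The Galois action on this group $\Z^b$ is finite, and it is the monodromy of the local system $R^1\pi_*\Z$. So it becomes trivial after base change by some multiplication map $[m]:A\to A$. We make this base change and replace $G_n$ by $\{(\gamma,a)\in G_n\times A\mid\bar\gamma=ma\}$. All our assumptions are preserved.

By Hilbert's Theorem 90, $\Z^b$ now has a basis of units $u_1,\dots,u_b$ defined on the generic fiber. After thinning, $\Gamma$ acts trivially on $\Z^b$. Then $[\Gamma,\Gamma]$ fixes every $u_i$, by Lemma \ref{line}. Choose a noncommutative $G_n$ and an element $c\in[G_n,G_n]$ of prime order $\ell$. It acts trivially on $A$ and on $H^*(S;\Z)$. By the Lefschetz formula, $S^c$ has Euler characteristic $1-b$.

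{\bf Case 1:} $b>0$. The classes of the $u_i$ span $H^1(S;\F_\ell)$ and come from $S/\langle c\rangle$. So all of $H^*(S;\F_\ell)$ lifts to $c$-equivariant cohomology. By \cite[Ch. VII, Th. 1.6]{Bredon}, the sum of the mod $\ell$ Betti numbers of $S^c$ then equals that of $S$, namely $1+b$. Hence $S^c$ has cohomology in some odd degree. By Lemma \ref{smith}, a component of $X^c$ has dimension at least $2q+1\ge\dim X$. This means that $c=1$, a contradiction.

{\bf Case 2:} $b=0$. Now $S^c\ne\emptyset$. By Lemma \ref{smith}, $X^c$ has a component $F$ that dominates $A$ and has dimension at least $2q$. So $F$ is a divisor, and $c$ acts on the tangent spaces of $X$ along $F$ with determinant different from $1$. On the other hand, by Hilbert's Theorem 90 the canonical bundle of $X$ has a nowhere vanishing section over the generic fiber, and this section is unique up to $K^*$. By Lemma \ref{line} it is fixed by $c$. So the determinant equals $1$ at a general point of $F$. This contradiction proves Theorem \ref{jordan}. \qed
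\end{sect}

\section{Proof of Theorem \ref{example}}
\label{pfexample}

\begin{sect}
Let $L$ be a symmetric very ample line bundle on $A$, and let $s_0,\dots,s_g$ be sections of $L$ without a common zero. Their Koszul complex shows that $t\mapsto[L]$ defines a homomorphism $\Z[t]/(t-1)^{g+1}\to K_0(A)$. Put
$$Q=\Z[t]/(t-1)^g,\qquad \sigma_m=1+t+\dots+t^{m-1},\qquad \varphi_0=(g+1)t^{-1}\in Q.$$
Let $P\subset Q$ be the set of elements $\varphi_0+f(t)$, where $f$ is a polynomial with nonnegative integer coefficients.

For $\varphi\in Q$, a {\sl torsor of type} $\varphi$ is an {\sl affine} variety $Y$ that is a torsor over $A$ under a vector bundle $T$ with
$$[T]=g-(t-1)\varphi\in K_0(A).$$
In particular, $T$ has rank $g$.
\end{sect}

\begin{lem}
\label{exist}
For every $\varphi\in P$ there is a torsor of type $\varphi$.
\end{lem}

\begin{proof}
Start with the subvariety $\{\sum s_ix_i=1\}$ of the total space of $(L^{-1})^{\oplus(g+1)}$. It is affine, because the regular functions $s_ix_i$ add up to $1$ and their nonvanishing loci are affine. It is a torsor under the kernel $T$ of $(L^{-1})^{\oplus(g+1)}\to\mathcal O_A$. Its type is $\varphi_0$, and $T^\vee$ is globally generated.

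We now add the monomials $t^e$ of $f$ one at a time, in nondecreasing order of $e$. Suppose that $Y$ has type $\varphi$ and that $T^\vee\otimes L^e$ is globally generated. A general homomorphism
$$(\lambda,s):T\oplus L^e\to L^{e+1}$$
is surjective, being a general section of a globally generated bundle of rank $g+1$. Let $T'$ be its kernel. Since $H^1(A,L^{e+1})=0$, there is an affine-linear map $h:Y\to L^{e+1}$ with linear part $\lambda$. The equation $h(y)+sx=0$ defines a closed, hence affine, subvariety of $Y\times_AL^e$. It is a torsor under $T'$, of type $\varphi+t^e$. Finally, $T'^\vee\otimes L^e$ is a quotient of $(T^\vee\otimes L^e)\oplus\mathcal O_A$, so it is globally generated and the induction continues.
\end{proof}

\begin{lem}
\label{prouhet}
Let $\psi\in Q$.
\begin{itemize}
\item[(i)] $\psi$ is a sum of terms $\pm t^e$ with pairwise distinct exponents. The exponents can all be taken larger than a given number, or all negative.
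\item[(ii)] For all large $m$, both $\sigma_m-\psi$ and $(g+1)\sigma_m+t^m\psi$ lie in $P$.
\end{itemize}
\end{lem}

\begin{proof}
We use Prouhet's classical identity. For every integer $n\neq0$, the product $\prod_{i=0}^{g-1}(1-t^{2^in})$ vanishes in $Q$. Hence $1=\sum_{j=1}^{2^g-1}\pm t^{jn}$. Write $\psi$ as a sum of terms $\pm t^i$, with repetitions, and multiply these terms by such expressions for $1$, with $n$ of fixed sign and $|n|$ growing rapidly. This proves (i).

For the first element in (ii), apply (i) to $\psi+\varphi_0$ with positive exponents. For the second, apply it to $\varphi_0$ with positive exponents and to $\psi$ with negative ones.
\end{proof}

\begin{lem}
\label{cancel}
Let $Y$ be an affine variety that is a torsor under a vector bundle on $A$. Two vector bundles of rank $g+1$ on $Y$ with the same class in $K_0(Y)$ are isomorphic.
\end{lem}

\begin{proof}
This is the stable range in $\A^1$-homotopy theory. The bundles are stably isomorphic, since $Y$ is affine. Bundles of rank $n$ on a smooth affine variety are classified by $\A^1$-homotopy classes of maps to $B\mathrm{GL}_n$ \cite{Morel,AHW}, and $Y\to A$ is an $\A^1$-weak equivalence. So it suffices to show that, for $n\ge g+1$, a map $A\to B\mathrm{GL}_{n+1}$ has at most one lift to $B\mathrm{GL}_n$ up to homotopy.

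The homotopy fiber is $\A^{n+1}\setminus0$, whose homotopy sheaves $\pi_i$ vanish for $i<n$ \cite{Morel}. At the $i$th stage of the Moore--Postnikov tower, the lifts are parametrized by a quotient of the $i$th Nisnevich cohomology group of $A$ with coefficients in a twist of $\pi_i$ \cite[Sect. 6]{AF}. For $i\ge n>\dim A$ this group vanishes too.
\end{proof}

\begin{prop}
\label{unique}
Let $Y$ be a torsor under $T$, of any type $\varphi\in Q$. There is a unique vector bundle of rank $g+1$ on $Y$ whose class is the pullback of $2g+1-[T]$. Up to isomorphism over $A$, its total space $X(Y)$ depends neither on $Y$ nor on $\varphi$. It is a Zariski locally trivial $\A^{2g+1}$-bundle over $A$.
\end{prop}

\begin{proof}
Uniqueness is Lemma \ref{cancel}. Let $Y'$ be a torsor under $T'$ of type $\varphi'$, where $\varphi+\varphi'=\sigma_m$. This equality gives $[T]+[T']+[L^m]=2g+1$. Torsors under vector bundles on an affine variety are trivial. Hence $Y\times_AY'\times_AL^m$ is the total space of $T'\oplus L^m$ over $Y$, and also the total space of $T\oplus L^m$ over $Y'$. Thus
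\begin{equation}
\label{swap}
X(Y)\cong Y\times_AY'\times_AL^m\cong X(Y')\quad\text{if }\varphi+\varphi'=\sigma_m .
\end{equation}
By Lemmas \ref{exist} and \ref{prouhet}(ii), such a $Y'$ exists for large $m$, with $\varphi'\in P$. So $X(Y)$ exists, is an $\A^{2g+1}$-bundle, and depends only on $\varphi$. We denote it by $X(\varphi)$. By \eqref{swap}, it is enough to compare two types $\varphi_1,\varphi_2\in P$.

Choose $m$ such that both $\sigma_m-\varphi_i$ lie in $P$, and let $\varphi$ be one of the $\varphi_i$. For a finite set $J$ of integers that are at least $m$, put $\varphi^J=\varphi+\sum_{j\in J}t^j\in P$. If $e\ge m$ exceeds all elements of $J$, then
$$\sigma_{e+1}-\varphi^{J\cup\{e\}}=\sigma_e-\varphi^J=(\sigma_m-\varphi)+\sum_{m\le j<e,\ j\notin J}t^j\in P.$$
Two applications of \eqref{swap} give $X(\varphi^{J\cup\{e\}})\cong X(\varphi^J)$. By induction, $X(\varphi^J)\cong X(\varphi)$ for all $J$. Finally, Lemma \ref{prouhet}(i), applied to $\varphi_1-\varphi_2$, gives sets $J_1,J_2$ with $\varphi_1^{J_1}=\varphi_2^{J_2}$.
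\end{proof}

\begin{sect}
Let $X$ be the affine variety of Proposition \ref{unique}, and let $p\equiv1\pmod{g+1}$ be a large prime. Choose integers $\alpha_0,\dots,\alpha_g$ that are congruent modulo $p^g$ to the $(g+1)$st roots of unity in $\Z_p$. Then $p\nmid\alpha_i$, and $p^g$ divides $\sum_i\alpha_i^j$ for $1\le j\le g$. Consider
$$\kappa=\sum_{i=0}^g t^{\alpha_i/p}:=\sum_{j=0}^g\sum_{i=0}^g\binom{\alpha_i/p}{j}(t-1)^j\in\Q[t]/(t-1)^{g+1}.$$
Its coefficients are integral at $p$, by the congruences and because $p>g$. They are integral at every other prime $\ell$, since $\alpha_i/p\in\Z_\ell$. So $\kappa=g+1+(t-1)\psi$ with $\psi\in Q$.

By Lemmas \ref{exist} and \ref{prouhet}(ii), for large $m$ there is a torsor $Y$ of type $(g+1)\sigma_m+t^m\psi$. Its bundle $T$ has class $2g+1-t^m\kappa$. Let $Y_p$ be the pullback of $Y$ under $[p]:A\to A$. It is finite over $Y$, hence affine, and $A[p]$ acts on it. Since $[p]^*L\cong L^{p^2}$, we have
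$$\bigl[[p]^*T\bigr]+[V]=2g+1,\qquad\text{where } V=\bigoplus_{i=0}^g(L^p)^{\otimes(\alpha_i+pm)}.$$
Proposition \ref{unique} now gives $X\cong Y_p\times_AV$.

For large $p$, the commutator pairing of the theta group of $L^p$ is nondegenerate on $A[p]$ \cite[Sect. 23]{Mumford}. So the elements of this group that lie over $A[p]$ and have order dividing $p$ form a copy of $\He_g(p)$. It acts on $Y_p$ through $A[p]$, and it acts on $V$. The resulting action on $X$ is faithful because $p\nmid\alpha_i$. This proves Theorem \ref{example}. \qed
\end{sect}

\section{Proof of Theorem \ref{sharp}}
\label{pfsharp}

\begin{sect}
For $d\ge3g+1$, multiply the variety of Theorem \ref{example} by an affine space.

Conversely, suppose that $X$ is affine, that $\dim X\le3g$, and that $\Aut(X)$ contains $G_p\cong\He_g(p)$ for all $p$ in an infinite set of primes. We seek a contradiction. Let $C_p$ be the center of $G_p$; we often drop the index $p$. Here thinning amounts to passing to an infinite subset of the primes, and we discard finitely many $p$ without comment. By Lemma \ref{reduction}, we may assume that there is an admissible map $\pi:X\dashrightarrow A$ whose general fiber is rationally connected, of dimension $r$.
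\end{sect}

\begin{lem}
\label{kernel}
If $p>r+1$, then the kernel of $G\to A$ is $C$.
\end{lem}

\begin{proof}
The kernel contains $C=[G,G]$. Suppose that it contains some $x\notin C$. Choose $y\in G$ such that $z=yxy^{-1}x^{-1}$ generates $C$. Let $V$ be a smooth projective model of $X$ on which $G$ acts biregularly. Let $F$ be the union of a $G$-orbit of components of $V^C$ that dominate $A$. We claim that $p$ divides $\chi(F_a,\cE)$ for every $G$-equivariant vector bundle $\cE$ on $F$ and general $a\in A$.

We may assume that $z$ acts on $\cE$ by a scalar. Suppose first that this scalar is not $1$. The element $x$ acts $\mathcal O_A$-linearly on $R^i\pi_*\cE$, and $y$ permutes its $p$ eigensheaves cyclically. So the rank of $R^i\pi_*\cE$ is divisible by $p$, and the claim holds for $\cE$.

In general, let $N$ be the determinant of a nonzero $z$-eigenbundle of the normal bundle of $F$. Then $z$ acts nontrivially on $N$, because $r<p$. The function $n\mapsto\chi(F_a,\cE\otimes N^n)$ is a polynomial with $p$-integral coefficients, of degree less than $p-1$. By the first case, it vanishes modulo $p$ at $p-1$ residues. So it vanishes identically modulo $p$, which proves the claim.

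Since $V_a$ is rationally connected, the holomorphic Lefschetz formula \cite{AS} for $z$ reads
$$1=\sum_F\int_{F_a}\mathrm{td}(F_a)\prod_j\bigl(1-\zeta_je^{-\xi_j}\bigr)^{-1}.$$
Here the $\xi_j$ are the Chern roots of the normal eigenbundles, and the $\zeta_j$ are primitive $p$th roots of unity. Expand each factor as
$$(1-\zeta e^{-\xi})^{-1}=\sum_{n\ge0}\zeta^n(e^{-\xi}-1)^n(1-\zeta)^{-n-1},$$
and group the roots that belong to the same eigenbundle. Terms of total order greater than $\dim F_a$ in the $e^{-\xi_j}-1$ vanish. By Riemann--Roch, the right side of the formula becomes a linear combination of numbers $\chi(F_a,\cE)$ with coefficients in $(1-\zeta)^{-r}\Z[\zeta]$. By the claim, $p$ divides $(1-\zeta)^r$ in $\Z[\zeta]$. This is impossible for $r<p-1$.
\end{proof}

\begin{sect}
\label{setW}
Thus $q=\dim A\ge g$. Let $W\subset X$ and $\phi:W\to A$ be given by Lemma \ref{minimal}. From now on $\Gamma$ acts on $A$ so that $\phi$ is equivariant. The image $\bar G\subset A[p]$ of $G$ is still $G/C\cong\F_p^{2g}$, and
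$$2g\le 2q\le\dim W\le\dim X\le3g.$$
We write $E_G$ for the Borel construction of a $G$-space $E$, and $H^*_G(E)$ for its cohomology. We shall show that certain characteristic classes vanish rationally, and then that they vanish at the fixed points of $C$.
\end{sect}

\begin{lem}
\label{nilpotent}
Let $E$ be a variety with a $\Gamma$-action and an equivariant morphism to $A$. Suppose that $H^j(E;\Q)=0$ for $j>\nu$. If $y\in H^j(E;\Z)$ is a product of Chern classes of $\Gamma$-equivariant vector bundles and $j>\nu-2g$, then $y$ is a torsion class.
\end{lem}

\begin{proof}
For large $p$, the group $H^*(E;\Z)$ has no $p$-torsion and $G$ acts on it trivially. Choose $a_1,\dots,a_{2g}\in G$ that map to a basis of $\bar G\subset A[p]=H_1(A;\F_p)$. Choose $e_i\in H^1(A;\F_p)$ with $e_i(\bar a_n)=\delta_{in}$, and pull these classes back to $E$.

The differential $d_2$ in the Borel spectral sequence of the cyclic group $\langle a_n\rangle$ gives a derivation $D_n$ of $H^*(E;\F_p)$ of degree $-1$. It kills $y$, since $y$ lifts to equivariant cohomology. A class in $H^1(A;\F_p)$ descends to $A/\langle\bar a_n\rangle$ exactly when it vanishes on $\bar a_n$. So, after scaling, $D_ne_i=\delta_{in}$.

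The product $e_1\cdots e_{2g}\,y$ has degree greater than $\nu$, so it is zero. Applying $D_1,\dots,D_{2g}$, we get $y\equiv0$ modulo $p$. This holds for infinitely many $p$, so $y$ is a torsion class.
\end{proof}

\begin{prop}
\label{key}
After thinning, there is a nonempty subset $M\subset W$, independent of $p$, with the following properties.
\begin{itemize}
\item[(i)] $C$ has a fixed point in $M$.
\item[(ii)] Let $y\in H^{2n}_G(W;\Z)$, where $1\le n\le g$, and suppose that $y$ vanishes in $H^{2n}(W;\Q)$. Then at every $C$-fixed point of $M$, the restriction of $y$ to $H^{2n}(BC;\Z)\cong\Z/p$ is zero.
\end{itemize}
\end{prop}

\begin{proof}
{\bf Step 1: a minimal torus.} Let $T\subset A$ be a real subtorus of least dimension that contains $\bar G_p$ for infinitely many $p$. Keep only these $p$, and put $M=\phi^{-1}(T)$. We shall use the following principle.
\begin{itemize}
\item[$(*)$] Let $\omega\in H^s(T;\Q)$ with $s>0$. If, for infinitely many $p$, the reduction of $\omega$ modulo $p$ is killed by contraction with $\bar G_p\subset H_1(T;\F_p)$, then $\omega=0$.
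\end{itemize}
Indeed, the vectors whose contraction with $\omega$ vanishes form a rational subspace, which defines a subtorus $T_0$. For large $p$, the corresponding kernel modulo $p$ is $T_0[p]$. So $T_0=T$ by minimality, and $\omega=0$.

{\bf Step 2: the ring $R=H^*_G(T;\Z_{(p)})$.} Put $T'=T/\bar G$, $\Lambda=\pi_1(T)$ and $\Lambda'=\pi_1(T')$. Choose a basis $v_i$ of $\Lambda$ such that
$$v_1/p,\dots,v_{2g}/p,v_{2g+1},\dots$$
is a basis of $\Lambda'$, and let $e_i'$ be the dual basis of $H^1(T';\Z)$.

The space $T_G$ is aspherical, with fundamental group $\Pi=G\times_{\bar G}\Lambda'$. This is a central extension of $\Lambda'$ by $C$, whose class in $H^2(T';\F_p)$ is the commutator form. Lift this form to an integral $2$-form $\theta$ in $e_1',\dots,e'_{2g}$. Modulo $p$ it has rank $2g$. Let $\tau$ generate $H^2(\C\P^\infty;\Z)$. The circle bundle over $T'\times\C\P^\infty$ with Euler class $p\tau-\theta$ is a $BC$-fibration over $T'$ with the same class, so it is homotopy equivalent to $T_G$. Since $p\tau-\theta$ is not a zero divisor, the Gysin sequence gives
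$$R=H^*(T';\Z_{(p)})[\tau]/(p\tau-\theta).$$
This ring has three properties.
\begin{itemize}
\item[(a)] The image of $R$ in $H^*(T;\F_p)$ is killed by contraction with $\bar G$.
\item[(b)] $R^j$ is torsion-free, hence embeds in $H^j(T;\Q)$, for $j\le g+1$.
\item[(c)] For $j\le2g$, the torsion of $R^j$ restricts to zero on the fiber $BC$ of $T_G\to T'$.
\end{itemize}

For (a), note that on $T$ the classes $e_1',\dots,e_{2g}'$ become divisible by $p$. So $\theta$ becomes divisible by $p^2$, and $\tau$ by $p$.

For (b) and (c), we use that $\theta^n$ is injective on $H^i(T';\F_p)$ if $i+n\le g$ and $p$ is large. This is the hard Lefschetz theorem for the standard symplectic form in $2g$ variables, reduced modulo $p$. Let $\sum_{i\le n}y_i\tau^i\in R^j$ be a torsion element, with $n\ge1$. Then $\sum p^{n-i}y_i\theta^i=0$, so $y_n\theta^n\equiv0$ modulo $p$. If $j-n\le g$, it follows that $p$ divides $y_n$, and the relation $p\tau=\theta$ lowers $n$. For $j\le g+1$ we can lower $n$ to $0$, which proves (b). For $j=2n\le2g$ we can remove the term $y_n\tau^n$, and the other terms restrict to zero on $BC$. Since $BC$ has no odd integral cohomology, this proves (c).

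{\bf Step 3: monodromy.} The fibrations $M\to T$ and $M_G\to T_G$ have the same fiber $S$, a fiber of $\phi$. Since $\dim W-2q\le g$, Lemma \ref{dimension} gives $H^j(S;\Z)=0$ for $j>g$.

For a suitable integer $N$, the module $H^*(S;\Z[1/N])$ is free and splits as $U\oplus U'$, where $\Lambda$ acts unipotently on $U$ and some element of the augmentation ideal of $\Z[\Lambda]$ acts invertibly on $U'$. Since $\Lambda$ is central in $\Pi$, the group $\Pi$ preserves this splitting, and $U'$ has no cohomology over $\Lambda$ or over $\Pi$.

By Minkowski's theorem, $C$ acts trivially on $U$. So $\Pi$ acts through a representation $\rho$ of $\Lambda'$ by integer matrices, in a basis independent of $p$. Let $v\in\Lambda'$. Then $\rho(v)^p$ is unipotent, and for large $p$ so is $\rho(v)$. Hence
$$\log\rho(pv)=p\log\rho(v)\equiv0\pmod p.$$
By $(*)$, applied to the entries of $\log\rho|_\Lambda$, the group $\Lambda$ acts trivially on $U$. The displayed equality shows that $\Pi$ does too.

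{\bf Step 4: degeneration.} By Step 3, the Serre spectral sequences of $M\to T$ and $M_G\to T_G$ have second pages $H^*(T)\otimes U$ and $R\otimes U$. We show by induction on $s$ that $d_s=0$ in both. By multiplicativity it suffices to consider $d_s$ on $U$. Since $U$ lies in degrees at most $g$, we may assume that $s\le g+1$.

In the first sequence, $d_s|_U$ is a matrix with entries in $H^s(T;\Z[1/N])$ that do not depend on $p$. They are the restrictions of the corresponding entries in $R^s$. By (a) and $(*)$ they vanish. By (b), the entries in $R^s$ vanish as well.

Therefore $H^*_G(M;\Z_{(p)})$ is a nonzero free graded $R$-module. In particular, it is nonzero in arbitrarily high degrees, so $G$ does not act freely on $M$. All stabilizers lie in $C$, which proves (i).

A class $y$ as in (ii) restricts to a torsion element of this free module. Its coordinates in a homogeneous basis are torsion elements of $R$ of degree at most $2g$. So (ii) follows from (c).
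\end{proof}

\begin{sect}
We can now finish the proof. After thinning, one of the following two cases holds for all $p$.

{\bf Case 1:} $C$ acts nontrivially on $W$. Let $x\in M$ be a fixed point of $C$, and let $c\ge 1$ be the codimension of $W^C$ in $W$ at $x$. By Lemma \ref{smith},
$$c\le\dim W-2q\le g.$$
Put $n=\lfloor g/c\rfloor$, so that $g<2cn\le2g$. Let $y$ be the $n$th power of the $c$th equivariant Chern class of the tangent bundle of $W$. By Lemma \ref{nilpotent} with $\nu=3g$, it vanishes in $H^*(W;\Q)$. But its restriction at $x$ is $(\mu_1\cdots\mu_c)^n\tau^{cn}\neq0$, where the $\mu_i\in\F_p$ are the nonzero weights of $C$ on the tangent space. This contradicts Proposition \ref{key}(ii).

{\bf Case 2:} $C$ acts trivially on $W$. Then $W\ne X$. Take a resolution $f:\tilde X\to X$ as in Sect. \ref{resolution} such that the preimage of $W$ is a divisor with simple normal crossings. Let $E$ be a component of this divisor; it is invariant after thinning. By Lemma \ref{minimal}(i), the projective morphism $f:E\to W$ is surjective and smooth. Its fibers have dimension
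$$e=\dim X-1-\dim W\le g-1.$$
Since $W$ is affine, $E$ has no rational cohomology above degree
$$\dim W+2e=\dim X-1+e\le4g-2.$$

Let $\cL$ be a $\Gamma$-equivariant $f$-very ample line bundle on $E$, and let $\lambda\in H^2_G(E;\Z)$ be its first Chern class. By Lemma \ref{nilpotent}, $\lambda^g$ vanishes in $H^*(E;\Q)$. Fix $w\in M$. We claim that for large $p$ the group $C$ acts trivially on $H^0(E_w,\cL)$.

Suppose that it does not. The automorphisms of the pair $(E_w,\cL)$ form a linear algebraic group that is independent of $p$. For large $p$, the image of $C$ lies in one of its maximal tori. Every weight of this torus on $H^0(E_w,\cL)$ is a rational combination of the vertices of the weight polytope, with denominators independent of $p$. So some vertex is nontrivial on $C$. The vertices are weights of $\cL$ at fixed points of the torus. Hence $C$ acts on $\cL$ with a weight $\mu\ne0$ at some fixed point of $E_w$.

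Let $m$ be the dimension of $E_w^C$ at that point. Let $F$ be the union of the components of $E^C$ that have relative dimension $m$ over $W$ and on which $\cL$ has weight $\mu$. Then $F$ is $G$-invariant, and it is smooth and projective over $W$. In the embedding of $E_w$ by $\cL$, the fiber $F_w$ is a union of components of a linear section. By B\'ezout's theorem, $0<\deg F_w\le\deg E_w<p$.

Consider the equivariant Gysin image
$$y=f_*\bigl(\lambda^{g+m}|_F\bigr)\in H^{2g}_G(W;\Z).$$
It vanishes in $H^*(W;\Q)$, because $\lambda^g$ vanishes in $H^*(E;\Q)$. Its restriction at $w$ is
$$\int_{F_w}\bigl(c_1(\cL)+\mu\tau\bigr)^{g+m}=\binom{g+m}{m}\deg(F_w)\,\mu^g\tau^g\ne0.$$
This contradicts Proposition \ref{key}(ii) and proves the claim.

Thus $C$ acts trivially on $E_w$ and on $\cL|_{E_w}$. Let $N_E$ be the normal bundle of $E$ in $\tilde X$. Take $\cL$ so positive that $\cL\otimes N_E$ is also $f$-very ample, and apply the claim to both bundles. We find that $C$ acts trivially on $N_E|_{E_w}$. It also acts trivially on $W$. So $C$ acts trivially on the tangent space of $\tilde X$ at a point of $E_w$, and therefore on $X$. This contradicts the faithfulness of the action and proves Theorem \ref{sharp}. \qed
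\end{sect}

\end{document}
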